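\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Differentiability of the Chv\'atal--Sankoff Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the longest common subsequence of two independent random words of lengths $xn$ and $yn$. We prove that the limit of its length divided by $n$ is a continuously differentiable function of $x,y>0$. This holds for every distribution on a finite alphabet, and also for the edit distance. Recent results of this kind for first and last passage percolation \cite{OA,JRS} require independent weights. As an application we give a criterion for the variance to be of order $n$ and verify it for binary words whose rarer letter has probability at most $1/10$.
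\end{abstract}

\section{Introduction}

\subsection{Longest common subsequences}

Let $\mu$ be a probability measure of full support on an alphabet with $k$ letters, $2\le k<\infty$. Let $X_i$ and $Y_i$, $i\in\Z$, be independent letters with law $\mu$. Fix $\sigma\in\{0,\frac12\}$. An {\bf alignment} of two words pairs some letters of the first with letters of the second, preserving their order. A pair of equal letters scores $1$ and a pair of unequal letters scores $\sigma$. We write $L(V,W)$ for the largest total score of an alignment of $V$ and $W$, and we set
$$L(m,n)=L(X_1\cdots X_m,\,Y_1\cdots Y_n).$$
If $\sigma=0$ this is the length of the {\bf longest common subsequence}. If $\sigma=\frac12$ then $m+n-2L(m,n)$ is the {\bf edit distance}.

Chv\'atal and Sankoff \cite{CS} observed that $\E L$ is superadditive. Hence the limit
$$g(x,y)=\lim_{n\to\infty}\frac1n\,\E L(\fl{xn},\fl{yn})$$
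exists. It is concave, homogeneous and symmetric, and $\gamma=g(1,1)$ is the Chv\'atal--Sankoff constant. Concavity allows countably many directions in which $g$ has a corner. As far as we know it has been open whether corners occur, even on the diagonal and for fair binary letters. Differentiability of $g$ is a hypothesis in the work of Amsalu, Houdr\'e and Matzinger \cite{AHM} on the local structure of optimal alignments.

Related models behave in both ways. If the events $\{X_i=Y_j\}$ are replaced by independent ones then Sepp\"al\"ainen \cite{Sep} found the limit explicitly, and it is differentiable. If one of the words is periodic then Bukh and Cox \cite{BC} showed that the limit is piecewise linear, so it does have corners.

Differentiability was recently proved for planar first passage percolation with Gamma weights by OpenAI \cite{OA}, and for planar last passage percolation with general i.i.d.\ weights by Jan\-ji\-gian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS}. Those arguments use a local change of measure and the independence of disjoint regions. An alignment is a last passage path, but here one letter controls a whole row of weights. Disjoint paths which run side by side read the same letters, and the weights cannot be changed locally.

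\subsection{Fluctuations}

Steele \cite{St} proved that $\Var\,L(n,n)=O(n)$, and Waterman \cite{W} conjectured that the variance does grow linearly. Lember and Matzinger \cite{LM} proved this for binary words in which one letter is sufficiently rare. Houdr\'e and Ma \cite{HM} extended their result to larger alphabets, with an explicit but extremely small bound on the probabilities of all letters but one.

\subsection{Results}

Our main result is that there are no corners.

\begin{theorem}\label{main}
For every $\mu$ and for $\sigma\in\{0,\frac12\}$ the function $g$ is continuously differentiable on $(0,\infty)^2$. In particular $\nabla g(1,1)=(\gamma/2,\gamma/2)$.
\end{theorem}

Two random words score on average at most $\gamma/2$ per letter. We say that a fixed word $w$ of length $p$ is {\bf better than random} if for some $q$
$$\E L(w,Y_1\cdots Y_q)>\frac\gamma2\,(p+q).$$

\begin{theorem}\label{variance}
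If some word is better than random then there is $c>0$ such that $\Var\,L(n,n)\ge cn$ for all large $n$.
\end{theorem}

\begin{corollary}\label{biased}
If $k=2$, $\sigma=0$ and one letter has probability at most $1/10$ then $\Var\,L(n,n)$ is of order $n$.
\end{corollary}

We do not settle Waterman's conjecture for fair binary letters, but Theorem \ref{variance} reduces it to a numerical inequality. Bukh and Cox \cite{BC} report a periodic word whose constant against a random word of the same length exceeds $0.82$. Given their computation it suffices to show that $\gamma\le0.82$. Simulations give $\gamma\approx0.812$, and Lueker \cite{Lu} proved that $\gamma<0.8263$.

\section{Notation}

We call $\{i\}\times\Z$ {\bf row} $i$. A {\bf path} in $\Z^2$ takes steps $(1,0)$, $(0,1)$ and $(1,1)$. The first two score $0$. The step from $(i-1,j-1)$ to $(i,j)$ has the score of the pair $X_i,Y_j$. For $u\le v$ let $L(u\to v)$ be the largest score of a path from $u$ to $v$, so that $L(m,n)=L((0,0)\to(m,n))$. We write $Y(y,y']$ for the word $Y_{y+1}\cdots Y_{y'}$.

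Adding or changing one letter changes $L$ by at most $1$. Thus $g$ is $1$-Lipschitz in each variable and the convergence to $g$ is locally uniform. Also, by the bounded differences inequality \cite{McD},
\begin{equation}\label{conc}
\E\exp\big(\zeta(L(m,n)-\E L(m,n))\big)\le \exp\big(\zeta^2(m+n)/8\big)\qquad\text{for all }\zeta\in\R.
\end{equation}
Superadditivity gives $\E L(m,n)\le g(m,n)$.

Put $\phi(y)=g(1,y)$. By concavity and symmetry, Theorem \ref{main} is equivalent to the differentiability of $\phi$ at every $\theta\ge1$. The first lemma deals with $\theta\ge k$.

\begin{lemma}\label{edge}
We have $\phi(y)<1$ for $y<k$ and $\phi(y)=1$ for $y\ge k$. Moreover $\phi'(k)=0$.
\end{lemma}

\begin{proof}
Let $T_n$ be the least $y$ such that $X_1\cdots X_n$ is a subsequence of $Y(0,y]$. It is a sum of $n$ positive i.i.d.\ variables with mean $k$. So $\phi(y)=1$ for $y\ge k$.

Let $y<k$. An alignment of $X_1\cdots X_n$ with score $(1-\epsilon)n$ or more contains at least $(1-2\epsilon)n$ pairs of equal letters. A fixed set of $\lceil(1-2\epsilon)n\rceil$ letters of $X$ forms a subsequence of $Y(0,\fl{yn}]$ with probability at most $e^{-cn}$, where $c>0$ does not depend on small $\epsilon$. If $\epsilon$ is small there are at most $e^{cn/2}$ such sets. Hence $\phi(y)<1$.

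Now let $T'_n$ be the least $y$ such that $X_1\cdots X_n$ with some letter deleted is a subsequence of $Y(0,y]$. Put $D_n=T_n-T_n'\ge0$. Let $N_n$ be the first position after $T'_n$ at which $Y$ has the letter $X_{n+1}$. Then $T'_{n+1}=\min(T_n,N_n)$. Given $X_1,\dots,X_n$ the variable $T'_n$ is a stopping time for $Y$, so $\E N_n=\E T'_n+k$. Therefore
$$\E D_{n+1}-\E D_n=\E(N_n-T_n)^+\ge0.$$
Fix two letters $\mathtt a\ne\mathtt b$. Suppose that $D_n\le R$, that the $R$ letters after $X_n$ and the $R$ letters after $Y_{T_n}$ all equal $\mathtt a$, and that $X_{n+R+1}=\mathtt b$. Then $T_{n+R}=T_n+R$ and $T'_{n+R}\ge T_n$, so $N_{n+R}>T_{n+R}$. Thus
$$\E D_{n+R+1}-\E D_{n+R}\ge\mu(\mathtt a)^{2R}\mu(\mathtt b)\,\P(D_n\le R).$$
By Markov's inequality $\E D_n$ cannot be bounded.

Embed successive blocks of $n$ letters of $X$ in $Y$, deleting one letter from each. The lengths used are i.i.d.\ with mean $kn-\E D_n$. So $\phi(k-\E D_n/n)\ge1-1/n$. By concavity the left derivative of $\phi$ at $k$ is at most $1/\E D_n$, which tends to zero.
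\end{proof}

The next lemma is a weak form of an estimate of Alexander \cite{A}.

\begin{lemma}\label{rate}
Suppose that $a\ge0$, $b>0$ and $\phi(\theta)=a+b\theta$. For every large $t$ there is an integer $y\ge0$ with $\E L(t,y)\ge at+by-t^{3/4}$.
\end{lemma}

\begin{proof}
Suppose this fails for a large $t$. Let $\zeta=t^{-1/2}$ and
$$Z_m=\sum_{y\ge0}\E\exp\big(\zeta(L(m,y)-am-by)\big).$$
Using (\ref{conc}) for $y\le2t/b$ and $L(t,y)\le t$ for larger $y$ we get $Z_t\le1/2$. Cut a path at the rows $t,2t,\dots$. For fixed cut points the pieces use disjoint sets of letters, so $Z_{nt}\le Z_t^n\le2^{-n}$. Jensen's inequality applied to the term $y=\fl{\theta nt}$ gives $\phi(\theta)<a+b\theta$, a contradiction.
\end{proof}

The last lemma of this section says that a slowly moving sequence cannot avoid the large values of independently shifted functions.

\begin{lemma}\label{sampling}
For every $\epsilon\in(0,1)$ there are $M_0$ and $K_0$ with the following property. Let $K\ge K_0$ and let $G_1,\dots,G_K:\R\to[0,\infty)$ be $2$-Lipschitz. Let $u_1,\dots,u_K$ be independent, each uniform on an interval of length at least $\Delta$. With $o_0=0$ define
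$$\Gamma=\inf_{o_1,\dots,o_K\in\R}\ \sum_{j=1}^K\big(|o_j-o_{j-1}|+G_j(u_j+o_j)\big).$$
Then with probability at least $1-\epsilon$ either $\Gamma\ge\Delta/M_0$, or $G_j(u_j)\le M_0\Gamma/K$ for all but at most $\epsilon K$ values of $j$.
\end{lemma}

\begin{proof}
Choose $\rho^*\ge0$ with
$$\sum_j\P(G_j(u_j)>\rho^*)\le\epsilon K/2\le\sum_j\P(G_j(u_j)\ge\rho^*).$$
By Hoeffding's inequality, with probability at least $1-e^{-\epsilon^2K/2}$ at most $\epsilon K$ of the $G_j(u_j)$ exceed $\rho^*$. So we may assume $\rho^*>0$. Let $\rho=\min(\rho^*,\Delta/K)$. We find $c=c(\epsilon)>0$ such that $\Gamma\ge cK\rho$ with probability at least $1-\epsilon/2$. The lemma then holds with $M_0=1/c$.

Suppose the sum for some sequence $(o_j)$ is less than $cK\rho$. We round it to multiples of $h=\rho/4$. Set $m_0=0$. Set $m_j=m_{j-1}$ if $|o_j-hm_{j-1}|\le h$, and otherwise let $m_j$ be an integer nearest to $o_j/h$. Then $|o_j-hm_j|\le h$. Between two changes of $m_j$ the sequence $o_j$ moves by more than $h/2$, so
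$$\sum_j|m_j-m_{j-1}|\le\frac3h\sum_j|o_j-o_{j-1}|\le12cK.$$
The number of integer sequences with this property is at most $c^{-12cK}\big(\frac{1+c}{1-c}\big)^K$. Choose $c<\epsilon/18$ so that this is at most $e^{\epsilon^2K/100}$.

Each of these sequences has $|hm_j|\le3c\Delta$. So the independent events $\{G_j(u_j+hm_j)\ge\rho\}$ have probabilities with sum at least $\epsilon K/2-3cK\ge\epsilon K/3$. The probability that fewer than $\epsilon K/6$ of them occur is at most $e^{-\epsilon^2K/18}$. For large $K$, with probability at least $1-\epsilon/2$, this happens for none of the sequences. In that case
$$\sum_jG_j(u_j+o_j)\ge(\epsilon K/6)(\rho/2)>cK\rho,$$
contrary to the choice of $(o_j)$.
\end{proof}

\section{Outline}

Suppose that $g$ has a corner in the direction $(1,\theta)$. We would like to attach a Busemann function to each of the two extreme tangent lines by measuring scores from a line that recedes to infinity. We cannot show that these limits exist. Instead we use the idea of Hoffman \cite{H}, who met the same problem in first passage percolation (see also \cite{GM}). When one averages over the position of the line the expected increments telescope, and their mean is the slope of the chosen tangent. As in Damron and Hanson \cite{DH} we pass to a weak limit of the averages. This gives two stationary functions $B^+$ and $B^-$.

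A path that is nearly optimal for both functions must follow a level curve of $B^+-B^-$. We let $S(t)$ be the cost of doing so for $t$ rows. Lemma \ref{rate} shows that $S(t)$ is at most of order $t^{3/4}$. We get a contradiction by showing that $S(t)$ grows almost linearly. The plan of confining paths by means of a corner and then counting them on many scales is also that of \cite{OA,JRS}. The two steps that replace the independence of the weights are as follows.

In Lemma \ref{diverge} we show that $S(t)\to\infty$. Otherwise there would be a family of disjoint paths that continue whatever the future letters of $X$ are. We destroy some of them by letting $X$ copy a piece of $Y$. This step uses that both words are random.

In Lemma \ref{growth} we show that $S(2Kt)$ is typically at least a constant times $KS(t)$. We take $K$ blocks of $t$ letters of $X$ and separate them by words of random length. This does not change the law of $X$, but it makes the level curve enter the blocks at independent uniform positions. By Lemma \ref{sampling} a path near the curve cannot find an unusually cheap crossing of most of the blocks.

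\section{Proofs}

Until the end of the proof of Theorem \ref{main} we assume that $\phi$ is not differentiable at some $\theta\ge1$. By Lemma \ref{edge} we have $\theta<k$ and $\phi(\theta)<1$. The one-sided derivatives $b^-=\phi'(\theta+)$ and $b^+=\phi'(\theta-)$ therefore satisfy $0<b^-<b^+\le1$. Put
$$a^\pm=\phi(\theta)-b^\pm\theta,\qquad a=\frac{a^++a^-}2,\qquad b=\frac{b^++b^-}2,\qquad\kappa=\frac{b^+-b^-}2.$$
The two tangents at $\theta$ give
\begin{equation}\label{corner}
g(m,\theta m+d)\le\phi(\theta)m+bd-\kappa|d|.
\end{equation}

\begin{lemma}\label{busemann}
On an extension of the probability space there are random functions $B^\pm$ on $\Z^2$ with $B^\pm(0,0)=0$ and the following properties.
\begin{enumerate}
\item Their increments along $(1,0)$ and $(0,1)$ lie in $\{0,\frac12,1\}$. The joint law of $X$, $Y$ and these increments is invariant under $\Z^2$.
\item $B^\pm(i,y)=\max_{z\le y}\big(B^\pm(i-1,z)+L(X_i,Y(z,y])\big)$. In particular $B^\pm(v)-B^\pm(u)\ge L(u\to v)$ for $u\le v$.
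\item $(X_i)_{i>0}$ is independent of the collection consisting of $Y$, $(X_i)_{i\le0}$ and the values of $B^\pm$ on the rows $i\le0$.
\item Almost surely $B^\pm(0,y)/y\to b^\pm$ as $|y|\to\infty$ and $B^\pm(i,0)/i\to a^\pm$ as $i\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U^\pm$ be uniform on $[0,1)$, independent of each other and of the letters. For $i\ge-n$ define
$$B^\pm_n(i,y)=\max_{z\le y}\Big(\fl{b^\pm z+U^\pm}+L\big((-n,z)\to(i,y)\big)\Big).$$
The increments of $B_n^\pm$ lie in $\{0,\frac12,1\}$. Jointly with the letters they are stationary in $y$, and the increments along $(0,1)$ have mean $b^\pm$. A shift in $i$ amounts to changing $n$. Choose $n$ uniformly in $\{1,\dots,N\}$ and take a subsequential weak limit, as $N\to\infty$, of the joint law of the letters and the increments.

The limit satisfies 1. Properties 2 and 3 hold for the increments of each $B_n^\pm$, and they pass to the limit. For 2 note that the maximum only needs those $z$ from just before the last occurrence of $X_i$ in $Y(-\infty,y]$ onward.

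Let $h_n=\E B_n^\pm(0,0)$. Then
$$h_n=\E\max_{0\le y\le n/b^\pm}\big(L(n,y)-b^\pm y\big)+O(1).$$
Every term in the maximum has mean at most $a^\pm n$, and the term $y=\fl{\theta n}$ has mean $a^\pm n-o(n)$. So $h_n/n\to a^\pm$ by (\ref{conc}). The mean increment of $B^\pm$ along $(1,0)$ is thus
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N(h_n-h_{n-1})=a^\pm.$$

Fix a sign. By the ergodic theorem the limits $\alpha=\lim B^\pm(i,0)/i$ and $\beta=\lim B^\pm(0,y)/y$ exist and have means $a^\pm$ and $b^\pm$. As the increments are bounded, both limits are invariant under $\Z^2$. By stationarity $B^\pm(nx,ny)/n\to\alpha x+\beta y$ in probability for positive integers $x,y$. So 2 gives $\alpha+\beta y\ge\phi(y)$ for all $y$. At $y=\theta$ the two sides have the same mean, so they are equal a.s. Hence $\beta\in[b^-,b^+]$. Its mean is an endpoint of this interval, so $\beta$ is constant. This proves 4.
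\end{proof}

Put $B=(B^++B^-)/2$ and $\Lambda=(B^+-B^-)/2$. We call $\Lambda(u)$ the {\bf label} of $u$. Labels of nearest neighbors differ by at most $1/2$. The {\bf excess} of a path $\pi$ from $u$ to $v$ is
$$e(\pi)=B(v)-B(u)-\text{score}(\pi).$$
It is additive along paths. Labels and excesses lie in $\frac14\Z$. By part 2 of Lemma \ref{busemann}
\begin{equation}\label{confine}
e(\pi)\ge|\Lambda(v)-\Lambda(u)|.
\end{equation}

On each row $\Lambda(i,y)/y\to\kappa$ as $|y|\to\infty$. So for $\lambda\in\R$ we can define the level curve
$$y_i=\min\{y:\Lambda(i,y)\ge\lambda\},$$
and then $\lambda\le\Lambda(i,y_i)<\lambda+1/2$. To view the configuration $\omega$ from a typical level curve, let $\Q$ be the restriction of the measure $\kappa^{-1}\P(d\omega)\,d\lambda$ to $\{y_0=0\}$. Let $\F$ be the $\sigma$-field generated by $\lambda$ and the collection in part 3 of Lemma \ref{busemann}. We call row $i$ {\bf $(\eta,s)$-regular} if for both signs and all $r\in\Z$
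$$|B^\pm(i,y_i+r)-B^\pm(i,y_i)-b^\pm r|\le\eta|r|+s.$$

\begin{lemma}\label{palm}
The measure $\Q$ has the following properties.
\begin{enumerate}
\item It is a probability measure, and the law of $\omega$ has density at most $1/(2\kappa)$ with respect to $\P$. The letters $(X_i)_{i>0}$ are i.i.d.\ with law $\mu$ and independent of $\F$.
\item The configuration seen from $(i,y_i)$, together with $\lambda-\Lambda(i,y_i)$, is stationary in $i$.
\item For each $\eta>0$ the probability that row $i$ is $(\eta,s)$-regular does not depend on $i$ and tends to $1$ as $s\to\infty$.
\item The sequence $y_i$ is nondecreasing, and $y_n/n\to\theta$ in probability.
\end{enumerate}
\end{lemma}

\begin{proof}
The lengths of the intervals $\{\lambda:y_0=y\}$, $y\in\Z$, form a stationary sequence under $\P$. They are at most $1/2$ and their averages tend to $\kappa$. They depend only on row $0$ of $\Lambda$. This gives 1.

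Moving the origin to $u$ and replacing $\lambda$ by $\lambda-\Lambda(u)$ preserves $\P(d\omega)\,d\lambda$. For $u=(1,j)$ this maps $\{y_0=0,\,y_1=j\}$ onto $\{y_{-1}=-j,\,y_0=0\}$. Summing over $j$ gives 2. Part 3 follows from 1, 2 and part 4 of Lemma \ref{busemann}.

If $z\le y$ attains the maximum in the recursion for $B^+(i,y)$ then $\Lambda(i,y)\le\Lambda(i-1,z)$. Thus $y_{i-1}\le y_i$. If row $n$ is $(\eta,s)$-regular then
$$|\Lambda(n,0)-\Lambda(n,y_n)+\kappa y_n|\le\eta|y_n|+s.$$
Here $\Lambda(n,y_n)$ is bounded and $\Lambda(n,0)/n\to(a^+-a^-)/2=-\kappa\theta$. As $\eta$ is arbitrary this proves 4.
\end{proof}

\begin{lemma}\label{uniform}
For every $\delta>0$ there is $s$ such that for all large $n$ the following holds with $\Q$-probability at least $1-\delta$. Given the sequence $(y_i)$, a uniform index $r\in\{1,\dots,n\}$ can be coupled with a uniform point $u\in[0,\theta n]$ so that $|y_r-u|\le s$ with probability at least $1-\delta$.
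\end{lemma}

\begin{proof}
Let $\beta=\delta/4<1$. Choose $N$ with $\Q(|y_N-\theta N|>\beta\theta N)\le\beta^2$. Call the block $(qN,(q+1)N]$ good if $y_i$ increases across it by an amount within $\beta\theta N$ of $\theta N$. By Lemma \ref{palm} and Markov's inequality, for large $n$ the following has probability at least $1-\delta$: the good blocks inside $(0,n]$ contain at least $(1-2\beta)n$ integers, and $y_n\le(1+\beta)\theta n$.

When $r$ is in such a block replace $y_r$ by a uniform point of $[y_{qN},y_{(q+1)N}]$. This moves it by at most $s=2\theta N$. These intervals do not overlap. So we obtain a measure on $[0,(1+\beta)\theta n]$ with mass at least $1-2\beta$ and density at most $1/((1-\beta)\theta n)$. It has mass at least $1-4\beta$ in common with the uniform law on $[0,\theta n]$.
\end{proof}

For an interval $I=[i,i']$ define
$$S(I)=\min_\pi\Big(1+e(\pi)+\max_{v\in\pi}|\Lambda(v)-\lambda|\Big),$$
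where $\pi$ runs over all paths from row $i$ to row $i'$. If $I\subset J$ then $S(I)\le S(J)$. Under $\Q$ the law of $S(I)$ depends only on the length of $I$. We write $S(t)=S([0,t])$. By (\ref{confine}), every path $\pi$ from $(i,y_i)$ to row $i'$ satisfies
\begin{equation}\label{Supper}
S([i,i'])\le2+2e(\pi).
\end{equation}

\begin{lemma}\label{diverge}
$S(t)\to\infty$ in $\Q$-probability.
\end{lemma}

\begin{proof}
Suppose not. Then with positive probability $\sup_tS([-t,0])<\infty$. Each row has finitely many points with labels in a given bounded set. So by compactness there is then a path of finite excess that visits every row $i\le0$. As excesses lie in $\frac14\Z$, all but finitely many of its steps have excess zero.

By (\ref{confine}) the label is constant on a path of excess zero. Let $\mathcal R_i$ be the set of labels of paths of excess zero that visit every row up to $i$. For each $R$ the number of points of $\mathcal R_i$ in $[\lambda-R,\lambda+R]$ is stationary and nonincreasing in $i$, and hence constant. Thus
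\begin{equation}\label{persist}
\mathcal R_i=\mathcal R_0\quad\text{for all $i$, $\Q$-a.s.,}
\end{equation}
and $\Q(\mathcal R_0\ne\emptyset)>0$. The points of row $0$ on the paths which define $\mathcal R_0$ form a stationary set under $\P$. When it is nonempty it has a positive density. So in that case $\mathcal R_0$ has an element within $o(x)$ of $x$ as $x\to\infty$.

We now choose letters of $X$ that violate (\ref{persist}). Fix a large integer $N$, put $m=N^3n$ and let $n\to\infty$. Implied constants depend only on $\theta$ and $b^\pm$. Let $w$ be the word with letters $Y_{\fl{\theta i}}$, $1\le i\le m$. Cut it into words $w^0,\dots,w^{N^3-1}$ of length $n$. As $\theta\ge1$, the letters of $w^q$ come from distinct positions in $J_q=(\theta qn,\theta(q+1)n]$. So if $(y,y']$ is disjoint from $J_q$ then $w^q$ and $Y(y,y']$ are independent random words. Using (\ref{conc}) and a union bound for (c), we see that for large $n$ the following $\F$-measurable conditions hold together with positive probability.
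\begin{enumerate}
\item[(a)] There are $\lambda_1,\dots,\lambda_N\in\mathcal R_0$ with $|\lambda_j-jNn|\le n$.
\item[(b)] $|B^\pm(0,y)-b^\pm y|\le(m+|y|)/N$ for all $y$.
\item[(c)] $|L(w^q,Y(y,y'])-g(n,y'-y)|\le n/N$ for all $q$ and all integers $-Nm\le y\le y'\le Nm$ such that $(y,y']$ contains no integer of $J_q$.
\end{enumerate}
Given $\F$, the event $X_1\cdots X_m=w$ has positive probability. Fix a configuration in which it occurs together with (a), (b), (c) and (\ref{persist}).

For each $j$ there is a path from row $0$ to row $m$ with excess zero and label $\lambda_j$. Cut it into $N^3$ pieces at the rows $qn$. If piece $q$ visits a position in $J_q$ then $|\lambda_j-\Lambda(qn,\fl{\theta qn})|\le2\theta n$. By (a), if $N>4\theta+2$ this happens for at most one $j$ for each $q$. So for one of the paths it happens for at most $N^2$ pieces. These pieces score at most $N^2n=m/N$ in total.

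Let this path run from $(0,y)$ to $(m,y')$ and write $y'=\theta m+d$. By (a) and (b) we have $y=O(m/N)$. Since $B(0,y')\le B(m,y')\le B(0,y)+m$, we have $y'=O(m)$. So (c) applies to all the other pieces, and the path scores at most $g(m,y'-y)+2m/N$. Its excess is zero. By (b) and (\ref{corner})
\begin{equation}\label{plantupper}
B(m,y')\le\phi(\theta)m+bd-\kappa|d|+O(m/N).
\end{equation}

If $|d|\ge2\theta n$ then (c) applies to every piece of the best path through the points $(qn,\fl{\theta qn+d})$. This gives $B(m,y')\ge bd+\phi(\theta)m-O(m/N)$. Comparing with (\ref{plantupper}) we get $d=O(m/N)$, which is also true if $|d|<2\theta n$.

Finally $w$ is a subsequence of $Y(0,\fl{\theta m}]$. So $B(m,\fl{\theta m})\ge m$, and $B(m,y')\ge m-O(m/N)$. As $\phi(\theta)<1$, this contradicts (\ref{plantupper}) when $N$ is large.
\end{proof}

Define $\psi(t)=\E_\Q\log S(t)$.

\begin{lemma}\label{growth}
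There is $M$ such that for every large $K$ and all $t\ge t_0(K)$
$$\psi(2Kt)\ge\psi(t)+0.9\log(K/M).$$
\end{lemma}

\begin{proof}
Let $\epsilon=1/100$ and fix $K\ge\max(K_0,2)$, with $K_0$ as in Lemma \ref{sampling}. Constants denoted by $C$ depend only on $\kappa$. The number $s\ge1$ will be large depending on $K$, and $t$ will be large depending on both.

{\it Randomizing the positions.} By Lemma \ref{palm} there are $\delta_t\to0$ with $\delta_t\ge t^{-1/10}$ such that
$$\max_{0\le n\le2Kt}\Q(|y_n-\theta n|>\delta_tt)\to0.$$
Put $n_j=\lceil t\,\delta_t^{1-j/(K+1)}\rceil$. Each term of the list $\delta_tt,n_1,\dots,n_K,t$ is of smaller order than the next.

We sample from $\Q$ as follows. First sample the variables that generate $\F$. Independently, for $1\le j\le K$, take random words $V_j$ of length $n_j$ and $W_j$ of length $t$, and a uniform $r_j\in\{1,\dots,n_j\}$, all independent. Let $V_j'$ consist of the first $r_j$ letters of $V_j$. Let $X_1X_2\cdots$ be $V'_1W_1V_2'W_2\cdots V'_KW_K$ followed by new random letters. Define $B^\pm$ on the positive rows by the recursion in Lemma \ref{busemann}. Given $r_1,\dots,r_K$ the configuration has law $\Q$. The word $W_j$ occupies
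$$I_j=[i_j,i_j+t]\subset[0,2Kt],\qquad i_j=(j-1)t+r_1+\dots+r_j.$$
Write $p_j=y_{i_j}$ and $p_j'=y_{i_j+t}$.

We next construct points $u_1,\dots,u_K$ in order. At step $j$ condition on $\F$, on all the words $V_i$ and $W_i$, and on $r_i$ and $u_i$ for $i<j$. This determines the level curve that we would get by using the whole of $V_j$. The point $p_j$ is its position after $r_j$ letters of $V_j$, and $r_j$ is still uniform. With probability tending to $1$ this part of the curve starts at $\theta(j-1)t+o(n_j)$. By stationarity Lemma \ref{uniform} applies to it. So if $s$ is large we can define $u_j$, with conditional law exactly uniform on $\theta(j-1)t+[0,\theta n_j]$, such that $\Q(|p_j-u_j|>s)\le\epsilon/K$. The $u_j$ are then independent of each other and of $(Y,W_1,\dots,W_K)$.

Define
\begin{align*}
H_j(z)&=\max_{z'\ge z}\big(L(W_j,Y(z,z'])-b(z'-z)\big),\\
G_j(z)&=\max_{x\in\Z}\big(H_j(x)-H_j(z)-|x-z|/K\big).
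\end{align*}
The function $H_j$ is bounded and $1$-Lipschitz. So $G_j$ is nonnegative and $2$-Lipschitz, and we extend it linearly to $\R$. It depends only on $W_j$ and $Y$. Thus we may apply Lemma \ref{sampling}, conditionally on $(Y,W_1,\dots,W_K)$, with $\Delta=\theta n_1\ge t^{9/10}$.

Put $S=S(2Kt)$. Lemma \ref{rate} gives a path from the origin to row $t$ whose mean excess under $\P$ is at most $t^{3/4}$. By (\ref{Supper}) and Lemma \ref{palm},
\begin{equation}\label{mean}
\E_\Q S(t)\le2+t^{3/4}/\kappa\qquad\text{for all large }t.
\end{equation}
Using this and Lemma \ref{diverge} for (iii), we can choose $s$ so that for all large $t$ the following hold together with probability at least $1-4\epsilon$.
\begin{enumerate}
\item[(i)] All the rows $i_j$ and $i_j+t$ are $(\kappa/(2K),s)$-regular.
\item[(ii)] $|p_j-u_j|\le s$ for all $j$.
\item[(iii)] $Ks\le S\le t^{4/5}$.
\item[(iv)] The conclusion of Lemma \ref{sampling} holds.
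\end{enumerate}
We work on this event.

{\it Comparing $H_j$ with the excess.} On each row $i$ listed in (i),
\begin{equation}\label{linear}
|\Lambda(i,y_i+r)-\lambda-\kappa r|\le\frac{\kappa|r|}{2K}+2s,\qquad\text{so}\qquad|r|\le\frac2\kappa\big(|\Lambda(i,y_i+r)-\lambda|+2s\big).
\end{equation}
Let $e_j(z,z')$ be the least excess of a path from $(i_j,z)$ to $(i_j+t,z')$, and let $E_j(z)=\min_{z'}e_j(z,z')$. By (\ref{confine}) and (\ref{linear})
$$|z'-p_j'|\le\frac2\kappa\big(e_j(z,z')+|z-p_j|/2+3s\big).$$
Put $c_j=B(i_j+t,p'_j)-B(i_j,p_j)-b(p_j'-p_j)$. By (i) the quantities $e_j(z,z')$ and $c_j-L(W_j,Y(z,z'])+b(z'-z)$ differ by at most
$$\frac\kappa{2K}\big(|z-p_j|+|z'-p_j'|\big)+2s\le\frac{e_j(z,z')+|z-p_j|}K+5s.$$
Minimizing over $z'$ we get for all $z$
\begin{equation}\label{compare}
\frac{E_j(z)}2-\frac{|z-p_j|}K-5s\ \le\ c_j-H_j(z)\ \le\ 2E_j(z)+\frac{|z-p_j|}K+5s.
\end{equation}
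We use this in two ways. The upper bound at $z$ and the lower bound at $x$, with $E_j(x)\ge0$, give
\begin{equation}\label{Gsmall}
G_j(z)\le2E_j(z)+2|z-p_j|/K+10s.
\end{equation}
The lower bound at $p_j$ and the upper bound at $z$, with $H_j(z)-H_j(p_j)\le G_j(p_j)+|z-p_j|/K$, give
\begin{equation}\label{Esmall}
E_j(p_j)\le2G_j(p_j)+4E_j(z)+4|z-p_j|/K+20s.
\end{equation}

{\it Following the best path.} Let $\pi$ attain the minimum in $S$, and let $(i_j,z_j)$ be its last point in row $i_j$. Then $\sum_jE_j(z_j)\le S$. Put $o_j=(\Lambda(i_j,z_j)-\lambda)/\kappa$. By (\ref{confine}) we have $\sum_j|o_j-o_{j-1}|\le S/\kappa$. By (\ref{linear}), (ii) and (iii)
$$|z_j-p_j|\le CS\qquad\text{and}\qquad|z_j-u_j-o_j|\le CS/K.$$
So (\ref{Gsmall}) gives $\sum_jG_j(u_j+o_j)\le CS$. Hence $\Gamma\le CS$, which is less than $\Delta/M_0$ for large $t$.

By (iv) we have $G_j(u_j)\le CM_0S/K$ for all but $\epsilon K$ values of $j$. Also $E_j(z_j)\le S/(\epsilon K)$ for all but $\epsilon K$ values of $j$. For the remaining $j$ we apply (\ref{Supper}), then (\ref{Esmall}) with $z=z_j$, and then (ii) and (iii). We get
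$$S(I_j)\le2+2E_j(p_j)\le MS/K,$$
where $M$ does not depend on $K$.

The inequality $S(I_j)\le S$ holds for every $j$ and every configuration, and $S(I_j)$ has the law of $S(t)$. Thus for $K\ge M$
$$\psi(2Kt)-\psi(t)=\E_\Q\,\frac1K\sum_{j=1}^K\log\frac S{S(I_j)}\ge(1-4\epsilon)(1-2\epsilon)\log\frac KM.$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $K$ so large that Lemma \ref{growth} applies and $0.9\log(K/M)\ge0.8\log(2K)$. Then $\psi(t)\ge0.8\log t-O(1)$ as $t$ runs over the powers of $2K$. But (\ref{mean}) and Jensen's inequality give $\psi(t)\le0.75\log t+O(1)$. This contradiction shows that $\phi$ is differentiable at every $\theta\ge1$. So $g$ is differentiable, and a differentiable concave function is continuously differentiable. The value of $\nabla g(1,1)$ follows from symmetry and homogeneity.
\end{proof}

As in \cite{LM}, we bound the variance by finding a change in $X$ that has a biased effect on the score.

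\begin{proof}[Proof of Theorem \ref{variance}]
Let $f(x,y)=\gamma(x+y)/2$, so that $g\le f$. The set $A=\{y:\phi(y)=f(1,y)\}$ is a compact subset of $(0,\infty)$. By Theorem \ref{main}, $\nabla g=\nabla f$ at $(1,y)$ for all $y\in A$. Let $w$, $p$ and $q$ be as in the definition of better than random. For a small $\delta>0$ there are then $\beta>0$ and a bounded neighborhood $U$ of $A$, bounded away from $0$, such that
$$g(1-\delta p,\,y-\delta q)+\delta\,\E L(w,Y(0,q])\ge f(1,y)+3\beta\qquad\text{for }y\in U.$$
Let $\xi$ be the word of length $m$ which consists of $\fl{\delta m}$ copies of $w$ followed by new random letters. For large $m$ superadditivity gives $\E L(\xi,Y(0,d])\ge f(m,d)+2\beta m$ whenever $d/m\in U$. Call a position $y$ good if
\begin{equation}\label{goodpos}
\E\big(L(\xi,Y(y,y+d])\,\big|\,Y\big)\ge f(m,d)+\beta m\qquad\text{whenever }d/m\in U.
\end{equation}
By the bounded differences inequality this fails with probability exponentially small in $m$.

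Cut $X_1\cdots X_n$ into blocks of length $m$. An optimal path for $L=L(n,n)$ cuts $Y(0,n]$ into corresponding windows, of lengths $d_j$. Let $L_j$ be its score in block $j$. Call $j$ good if $d_j/m\in U$ and the window starts at a good position, and bad otherwise. An incomplete last block is counted as bad. It changes the estimates below by $O(m)$. We claim that
\begin{equation}\label{fewbad}
\lim_{m\to\infty}\limsup_{n\to\infty}\frac1n\,\E\sum_{j\text{ bad}}(m+d_j)=0.
\end{equation}

There are $\exp(O(n\log m/m))$ ways to cut $Y(0,n]$ into windows. For each fixed way the block scores are independent and satisfy (\ref{conc}). Hence
$$\E L\le\E\sum_jg(m,d_j)+O\big(n\sqrt{\log m/m}\big).$$
Also $\E L=\gamma n-o(n)$ and $\sum_jf(m,d_j)=\gamma n$. There is $c_1>0$ such that $f(m,d)-g(m,d)\ge c_1(m+d)$ when $d/m\notin U$. This controls the blocks with $d_j/m\notin U$. The other windows have length $O(m)$ and start at distinct positions. So the bad ones among them contribute at most $O(mn)$ times the probability that (\ref{goodpos}) fails. This proves (\ref{fewbad}).

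Let $L^{(j)}$ be the optimal score after block $j$ is replaced by $\xi$. It is at least $L-L_j$ plus the score of $\xi$ against window $j$. We have $\E\sum_jL_j\le\gamma n$. So by (\ref{goodpos}) and (\ref{fewbad}) we can fix $m$ such that for all large $n$
$$\sum_j\big(\E L^{(j)}-\E L\big)\ge\beta n/2,$$
where the sum is over complete blocks. Let $F_j$ be the conditional expectation of $L-\E L$ given block $j$. Then $\max|F_j|\ge\E L^{(j)}-\E L$. Each value of a block has probability at least $(\min\mu)^m$. The $F_j$ are mutually orthogonal projections of $L-\E L$. By the Cauchy--Schwarz inequality
$$\Var\,L\ge\sum_j\E F_j^2\ge(\min\mu)^m\,\frac mn\Big(\frac{\beta n}2\Big)^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{biased}]
Let the letters be $0$ and $1$, with $\mu(1)=\epsilon\le1/10$. A word of $p$ zeros scores $p-o(p)$ against $\fl{p/(1-\epsilon)}$ random letters. So by Theorem \ref{variance} and \cite{St} it is enough to show that
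$$\gamma<\gamma_0=\frac{2(1-\epsilon)}{2-\epsilon}.$$

Call a path from the origin greedy if it takes a diagonal step exactly when the next letters of $X$ and $Y$ are equal. If $L(n,n)\ge j$ then some greedy path makes $j$ diagonal steps after at most $2(n-j)$ other steps. Give weight $1/5$ to each of these other steps and multiply the weights along a path.

Let $\P'$ be the law under which the letter $1$ has probability $2\epsilon$. After a diagonal step the next two letters are new, and they differ with probability $4\epsilon(1-2\epsilon)$. From two unequal letters there are two possible steps, one keeping the $0$ and one keeping the $1$. Their probabilities of leading to equal letters sum to $1$, and so do their probabilities of leading to unequal letters. So the expected total weight of the ways to reach the next diagonal step is $\sum_{r\ge1}5^{-r}=1/4$. The greedy paths stopped at their $j$th diagonal step therefore have expected total weight $\alpha^j$, where $\alpha=1-3\epsilon(1-2\epsilon)$. Hence
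$$\P'(L(n,n)\ge j)\le\alpha^j\,5^{2(n-j)}.$$

Suppose that $\gamma\ge\gamma_0$. Then there is $j=\gamma_0n-o(n)$ with $\P(L(n,n)\ge j)\to1$. By the law of large numbers for the likelihood ratio this event has $\P'$-probability at least $e^{-2Dn-o(n)}$, where
$$D=-\epsilon\log2+(1-\epsilon)\log\frac{1-\epsilon}{1-2\epsilon}.$$
It follows that
$$\gamma_0\log\alpha+2(1-\gamma_0)\log5+2D\ge0.$$
Each of the three terms, divided by $\epsilon$, is increasing on $(0,1/10]$. For the first this is because $-\log\alpha$ is concave there and vanishes at $0$, while $\gamma_0$ decreases. For the second we have $1-\gamma_0=\epsilon/(2-\epsilon)$. For the third, $D/\epsilon+\log2$ is a power series in $\epsilon/(1-\epsilon)$ with positive coefficients. At $\epsilon=1/10$ the three terms are less than $-0.259$, $0.170$ and $0.074$. So their sum is negative for all $\epsilon\le1/10$, a contradiction.
\end{proof}

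\end{document}
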